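\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{eg}[defi]{Example}
\newtheorem{conj}[defi]{Conjecture}
\newtheorem{prob}[defi]{Problem}

\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\D}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\EEnd}{\mathcal{E}\mathit{nd}}
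\newcommand{\stsh}{\mathcal{O}}
\newcommand{\Lot}{\otimes^{\mathrm{L}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bL}{\boldsymbol{\Lambda}}
\newcommand{\bG}{\boldsymbol{\Gamma}}

\title[Motivic equivalences for non-commutative crepant resolutions]{Motivic equivalences for non-commutative crepant resolutions of symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \textit{motivic equivalence} between two crepant resolutions is a functor between their derived categories that becomes invertible on non-commutative motives. Such a functor identifies algebraic $K$-theory, Hochschild homology and cyclic homology.
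We prove that every non-commutative crepant resolution of an affine symplectic variety is motivically equivalent to every projective symplectic resolution.
We also prove that all non-commutative crepant resolutions are motivically equivalent for arbitrary symplectic quotient singularities, and for smoothable singularities that are regular in codimension three.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
Let $X = \Spec R$ be an affine variety with normal Gorenstein singularities.
A \textit{non-commutative crepant resolution} (= NCCR) of $X$ is an algebra $\Lambda = \End_R(M)$, with $M \neq 0$ reflexive, that has finite global dimension and is maximal Cohen-Macaulay over $R$.
There are often infinitely many of them, and the central question about them is the following.

\begin{conj}[Van den Bergh {\cite[Conjecture 4.6]{VdB04}}] \label{conj VdB}
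Any two crepant resolutions of $X$, commutative or not, are derived equivalent.
\end{conj}

This holds in dimension at most three for NCCRs and projective crepant resolutions \cite{VdB04, IR08}.
In higher dimensions, Iyama and Wemyss gave a sufficient condition in terms of depth \cite{IW13}, and Enomoto treated certain singularities that reduce to isolated threefold singularities modulo a regular sequence \cite{Eno26}.
The analogous statement for strongly crepant categorical resolutions was recently disproved by Hu and Schimpf \cite{HS26}.

For symplectic singularities, Kaledin proved that projective symplectic resolutions are derived equivalent \'etale locally on $X$ \cite{Kal08}.
Bezrukavnikov and Kaledin proved that a symplectic resolution of $V/G$ is derived equivalent to $\CC[V] \rtimes G$ \cite{BK04}.
These theorems produce particular NCCRs from a resolution, and they do not apply to an NCCR that is given in advance.
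For an arbitrary NCCR, even the following consequence of Conjecture \ref{conj VdB} has been open, to the best of our knowledge.

\begin{prob} \label{prob}
Do all crepant resolutions of $X$ have the same algebraic $K$-theory and the same cyclic homology?
More generally, do they have the same non-commutative motive?
\end{prob}

A numerical form of this problem is the conjecture that the periodic cyclic homology of an NCCR computes the stringy Euler number of $X$ (\cite[Conjecture 5.14]{VdB22}, \cite[Question 4.11]{DD22}).
In this article we solve Problem \ref{prob}, integrally and in every dimension, for three classes of singularities.

\subsection{Results}
A \textit{motivic equivalence} is a functor whose right adjoint is inverse to it in the category of non-commutative motives, and which keeps this property after we impose any support condition on $X$.
See Definition \ref{def motivic} for details.

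\vspace{3mm}
\noindent
\textbf{$\bullet$ Symplectic resolutions.}
Our main result is the following.
We do not assume that $X$ has a $\mathbb{G}_m$-action, nor that $M$ is Cohen-Macaulay.

\begin{thm}[= Theorem \ref{thm resolution}] \label{intro resolution}
Let $X$ be an affine symplectic variety, $\pi : Y \to X$ a projective symplectic resolution, and $\Lambda$ any NCCR of $X$.
Then there is a motivic equivalence $\D(\Lambda) \to \D(Y)$.
\end{thm}

\begin{cor}[= Corollary \ref{cor invariants}]
In this situation we have
\begin{gather*}
K_i(\Lambda) \simeq K_i(Y), \qquad \HH_i(\Lambda) \simeq \bigoplus_{p-q=i} H^q(Y, \Omega_Y^p), \\
\HP_i(\Lambda) \simeq \bigoplus_{j \equiv i \bmod 2} H^j(Y, \CC).
\end{gather*}
For each closed point $x \in X$, the lattice spanned by the simple $\Lambda$-modules at $x$, with its Euler form, is isometric to the Grothendieck group of sheaves on $Y$ supported on $\pi^{-1}(x)$.
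\end{cor}

\noindent
\textbf{$\bullet$ Symplectic quotient singularities.}
Most symplectic quotient singularities have no symplectic resolution.
For them, the skew group algebra takes the place of $Y$.

\begin{thm}[= Theorem \ref{thm quotient}] \label{intro quotient}
Let $G \subset \Symp(V)$ be a finite subgroup and $\Lambda$ any NCCR of $V/G$.
Then there is a motivic equivalence $\D(\Lambda) \to \D(\CC[V] \rtimes G)$.
\end{thm}

\noindent
\textbf{$\bullet$ Smoothable singularities.}
The third result does not involve a symplectic form.

\begin{thm}[= Theorem \ref{thm smoothable}] \label{intro smoothable}
Assume that $X$ is smoothable and that $\codim_X \Sing(X) \geq 4$.
Then any two NCCRs of $X$ are motivically equivalent.
\end{thm}

We do not prove Conjecture \ref{conj VdB} itself for these singularities: we do not claim that our functors are equivalences of categories.

The main step is to lift an arbitrary NCCR to a one-parameter deformation, and to show that the lift becomes Morita equivalent to the standard model after the parameter is inverted.
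We then specialize this Morita equivalence.

Several ingredients have precedents.
Karmazyn lifted tilting bundles and their endomorphism algebras \cite{Kar18}.
Hara used depth estimates to control the lifts of a tilting bundle restricted to a large open subset \cite[Section 4]{Har17}, and Losev deformed Procesi sheaves in a similar way \cite{Los21}.
We use this technique for a bundle that is defined only on such an open subset.
Specializing an isomorphism of generic fibers is the method by which Huybrechts \cite{Huy97} and Rie{\ss} \cite{Rie14} compared birational symplectic varieties, and Namikawa used it for Grothendieck groups \cite{Nam04}.
The simplicity of the skew group ring of the Weyl algebra, which we need for Theorem \ref{intro quotient}, also plays a key role in \cite{BK04}.

\subsection{Plan of the article}
Section \ref{sect prelim} collects known results.
In Section \ref{sect motivic} we define motivic equivalences and obtain them by specialization.
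In Section \ref{sect du Val} we describe an NCCR outside a subset of codimension four, and in Section \ref{sect deformation} we lift it.
The three theorems are proved in Section \ref{sect proofs}.
Section \ref{sect example} contains applications and a counter-example to lifting.

\subsection{Notations}
The ground field is $\CC$, and varieties are integral and separated.
\begin{enumerate}
\item[$\bullet$] $\D(Y)$, $\D(\Lambda)$ : the bounded derived category of coherent sheaves, or of finitely generated right modules, with its standard dg enhancement.
\item[$\bullet$] $\D_Z(Y)$, $\D_Z(\Lambda)$ : the subcategory of objects supported over a closed subset $Z \subset X$.
\item[$\bullet$] $\add N$ : the category of direct summands of finite direct sums of copies of $N$.
\item[$\bullet$] $\bR, \bL, \bY, \dots$ : objects over $\CC[[t]]$. A subscript $t$ means that $t$ is inverted.
\end{enumerate}

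\section{Preliminaries} \label{sect prelim}

\subsection{Reflexive modules and local cohomologies}

A non-zero reflexive module $M$ is called \textit{modifying} if $\End_R(M)$ is maximal Cohen-Macaulay.

\begin{lem}[{\cite[Section 4]{AG60}}] \label{lem AG}
Let $R$ be a Noetherian normal domain with fraction field $F$, and $M \neq 0$ a reflexive $R$-module.
\begin{enumerate}
\item[(1)] $\End_R(M)$ is a maximal order: a subalgebra of $\End_F(M \otimes F)$ that contains it and is finite over $R$ is equal to it.
\item[(2)] If $R$ is regular and $M$ is modifying, then $M$ is projective.
\end{enumerate}
\end{lem}

\begin{lem} \label{lem depth}
Let $X = \Spec R$ be a normal Cohen-Macaulay variety, $X^{\circ} \subset X$ an open subset whose complement has codimension at least four, and $N$ a reflexive $R$-module.
Then $H^0(X^{\circ}, N) = N$, and the following hold.
\begin{enumerate}
\item[(1)] If $N$ is maximal Cohen-Macaulay, then $H^1(X^{\circ}, N) = H^2(X^{\circ}, N) = 0$.
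\item[(2)] If $N$ is maximal Cohen-Macaulay on $X^{\circ}$, then $H^1(X^{\circ}, N)$ is a finitely generated torsion $R$-module.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion follows from reflexivity.
Put $Z := X \setminus X^{\circ}$.
We have $H^i(X^{\circ}, N) \simeq H^{i+1}_Z(N)$ for $i \geq 1$, so (1) follows from $\depth_Z N \geq 4$.

By Grothendieck's finiteness theorem \cite[Expos\'e VIII]{SGA2}, the module $H^i_Z(N)$ is finitely generated for $i < r$ provided that
\[ \depth N_x + \codim_{\overline{\{x\}}} (Z \cap \overline{\{x\}}) \geq r \]
for all $x \in X^{\circ}$.
In (2) this holds with $r = 4$.
\end{proof}

\subsection{Deformations of algebras} \label{subsect deformation}

A \textit{deformation} of a Noetherian algebra $B$ is a $t$-adically complete and $t$-torsion free $\CC[[t]]$-algebra $\bB$ with $\bB/t\bB = B$.
We use the following standard facts freely.
\begin{enumerate}
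\item[$\bullet$] $\bB$ is Noetherian, and $t$ lies in its Jacobson radical.
\item[$\bullet$] If $B$ has finite global dimension, then so does $\bB$.
\item[$\bullet$] A $\bB$-module $Q$ is finitely generated if and only if it is $t$-adically separated and $Q/tQ$ is finitely generated.
\end{enumerate}
We say that $X = \Spec R$ is \textit{smoothable} if $R$ has a commutative deformation $\bR$ such that $\bR_t$ is regular.

\subsection{Symplectic resolutions}

A normal variety $X$ is \textit{symplectic} if its smooth locus carries a symplectic form that extends to a regular $2$-form on a resolution.
Such a variety has rational Gorenstein singularities \cite{Bea00}.
A resolution is \textit{symplectic} if the extended form is non-degenerate, or equivalently, if it is crepant.

In this subsection $\pi : Y \to X = \Spec R$ is a projective symplectic resolution.

\begin{prop}[{\cite[Theorem 2.3]{Kal06}, \cite{Nam11}}] \label{prop strata}
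There is an open subset $X^{\circ} \subset X$, whose complement has codimension at least four, with the following property.
For each closed point $x \in X^{\circ}$ we have
\[ \widehat{\stsh}_{X,x} \simeq \CC[[u, v, z_1, \dots, z_k]]^H \]
for a finite, possibly trivial, subgroup $H \subset \SL_2(\CC)$ acting on $u$ and $v$.
Over this ring, $\pi$ is the base change of the minimal resolution of $\CC^2/H$.
\end{prop}

We recall the reason for the last assertion.
Both schemes are projective crepant resolutions, so they are isomorphic in codimension one, and they agree over the generic point of the singular locus.
Hence the transform of a $\pi$-ample divisor has positive degree on each exceptional curve of the second scheme.
It is therefore ample, and the two schemes coincide.

The next result is the existence of Kaledin's \textit{twistor deformation}, which is attached to an ample line bundle on $Y$.

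\begin{thm}[{\cite[Lemmas 2.2 and 2.5]{Kal08}}] \label{thm twistor}
There are a commutative deformation $\bR$ of $R$ and a projective morphism $\varpi : \bY \to \Spec \bR$, with $\bY$ flat over $\CC[[t]]$, such that $\varpi$ restricts to $\pi$ over $t = 0$ and is an isomorphism over $t \neq 0$.
\end{thm}

Every closed point of $\bY$ lies on the smooth Cartier divisor $Y$.
Thus $\bY$ is regular, and so is $\bR_t$.

\section{Motivic equivalence} \label{sect motivic}

We recall the category of non-commutative motives from \cite{Tab05}.
Its objects are small dg categories over $\CC$.
The group of morphisms from $\mathcal{C}$ to $\mathcal{C}'$ is the Grothendieck group of the triangulated category of $(\mathcal{C}, \mathcal{C}')$-bimodules that are perfect over $\mathcal{C}'$.
Every \textit{additive invariant} factors through this category.
Examples are algebraic $K$-theory, Hochschild homology, and cyclic homology together with its negative and periodic versions.

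In this section $X = \Spec R$ is an affine variety.
The letters $\mathcal{X}$ and $\mathcal{X}'$ stand for either a smooth variety projective over $X$, or a module-finite $R$-algebra of finite global dimension.

\begin{defi} \label{def motivic} \rm
Let $\Phi : \D(\mathcal{X}) \to \D(\mathcal{X}')$ be a functor given by a kernel, and let $\Psi$ be its right adjoint.
We call $\Phi$ a \textit{motivic equivalence} if, for every closed subset $Z \subset X$, the functors $\Phi$ and $\Psi$ preserve the property of being supported over $Z$, and induce mutually inverse isomorphisms between the motives of $\D_Z(\mathcal{X})$ and $\D_Z(\mathcal{X}')$.
\end{defi}

For a variety $Y$, let $\cS(Y)$ be the category of coherent sheaves on $Y \times Y$ that are set-theoretically supported on $Y \times_X Y$.
For an algebra $\Lambda$, let $\cS(\Lambda)$ be the category of finitely generated $\Lambda \otimes_{\CC} \Lambda^{\mathrm{op}}$-modules that are set-theoretically supported on the diagonal of $X \times X$.

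A bounded complex with cohomologies in $\cS(\mathcal{X})$ defines an endofunctor of each $\D_Z(\mathcal{X})$.
The induced endomorphism of the motive depends only on the class of the complex in $K_0(\cS(\mathcal{X}))$.
To obtain a motivic equivalence, it is therefore enough to show that the cones of the unit and of the counit have class zero in these groups.
For this we use the following observation.

\begin{lem} \label{lem specialization}
Let $\bB$ be a ring or a scheme that is flat over $\CC[t]$, and let $B$ be its fiber at $t = 0$.
Let $\cS$ be a Serre subcategory of the category of (quasi-coherent) $B$-modules.
Let $\bW$ be a complex over $\bB$ with bounded (quasi-coherent) cohomologies, all killed by a power of $t$.
Put $W := \bW \Lot_{\CC[t]} \CC$.
If the cohomologies of $W$ lie in $\cS$, then $[W] = 0$ in $K_0(\cS)$.
\end{lem}

\begin{proof}
Put $H^j := H^j(\bW)$.
Since $H^j/tH^j$ embeds into $H^j(W)$, it lies in $\cS$, and so do its quotients $t^aH^j/t^{a+1}H^j$.
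Thus $\bW$ is a finite iterated extension of shifts of objects $Q \in \cS$.
For such a $Q$, the complex $Q \Lot_{\CC[t]} \CC$ has cohomology $Q$ in degrees $-1$ and $0$, and no other cohomology.
Its class is therefore zero.
\end{proof}

\begin{prop} \label{prop algebra}
Let $\Lambda$ and $\Gamma$ be module-finite $R$-algebras of finite global dimension, with deformations $\bL$ and $\bG$.
Let $\bK$ be a $(\bL, \bG)$-bimodule over $\CC[[t]]$ that is $t$-torsion free and $t$-adically separated.
Assume the following.
\begin{enumerate}
\item[(i)] $K := \bK/t\bK$ is $R$-central and finite over $R$.
\item[(ii)] $\bK_t$ gives a Morita equivalence between $\bL_t$ and $\bG_t$.
\end{enumerate}
Then $- \Lot_{\Lambda} K : \D(\Lambda) \to \D(\Gamma)$ is a motivic equivalence.
\end{prop}

\begin{proof}
By Section \ref{subsect deformation}, the bimodule $\bK$ is finitely generated, and hence perfect, on each side.
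Let $\bW$ and $\bW'$ be the cones of the unit and the counit
\[ \bL \to \RHom_{\bG}(\bK, \bK), \qquad \RHom_{\bG}(\bK, \bG) \Lot_{\bL} \bK \to \bG. \]
They are complexes over $\bL \otimes_{\CC[t]} \bL^{\mathrm{op}}$ and $\bG \otimes_{\CC[t]} \bG^{\mathrm{op}}$.
Their cohomologies are bounded, and finitely generated as left modules over $\bL$ and $\bG$, respectively.
By (ii) these cohomologies vanish after $t$ is inverted, so they are killed by a power of $t$.

Since $\bK$ is $t$-torsion free and perfect on each side, the derived reductions of $\bW$ and $\bW'$ are the cones of the unit and the counit for $K$.
By (i), the cohomologies of these cones lie in $\cS(\Lambda)$ and $\cS(\Gamma)$, and both adjoint functors preserve supports.
Now apply Lemma \ref{lem specialization}.
\end{proof}

\begin{prop} \label{prop variety}
Let $\varpi : \bY \to \Spec \bR$ be as in Theorem \ref{thm twistor}.
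Let $\bL$ be a module-finite $\bR$-algebra that is a deformation of an $R$-algebra $\Lambda$ of finite global dimension.
Let $\bK$ be a $t$-torsion free coherent sheaf on $\bY$ with a homomorphism of $\bR$-algebras $\bL \to \End_{\bY}(\bK)$.
Assume that $\bK_t$ is a non-zero vector bundle on $\bY_t = \Spec \bR_t$, and that $\bL_t \to \End(\bK_t)$ is an isomorphism.
Put $K := \bK/t\bK$.
Then $- \Lot_{\Lambda} K : \D(\Lambda) \to \D(Y)$ is a motivic equivalence.
\end{prop}

\begin{proof}
The right adjoint is $\RHom_Y(K, -)$.
Both functors are $R$-linear, so they preserve supports.
Since $\bY$ is regular, $\bK$ is perfect.
Let $\bK^{\vee}$ be its derived dual, and let $\bW$ and $\bW'$ be the cones of
\[ \bL \to \RHom_{\bY}(\bK, \bK), \qquad \bK^{\vee} \boxtimes^{\mathrm{L}}_{\bL} \bK \to \stsh_{\Delta}. \]
The second morphism is defined on $\bY \times_{\CC[t]} \bY$ and is adjoint to the evaluation map.
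Both cones are bounded, because $\bK$ is perfect and $\bL$ has finite global dimension.
By Morita theory they vanish after $t$ is inverted.

The cohomologies of $\bW$ are finite over $\bR$.
For $\bW'$, choose two affine open subsets of $\bY$, and present their coordinate rings as quotients of polynomial rings $P_1$ and $P_2$ over $\bR$.
On the second subset, resolve $\bK$ by finitely generated free $\bL \otimes_{\bR} P_2$-modules.
This shows that, on the product of the two subsets, each cohomology of $\bW'$ has a finite filtration whose factors are finite $P_1 \otimes_{\bR} P_2$-modules.
Hence the cohomologies of $\bW$ and of $\bW'$ are killed by a power of $t$.

The derived reductions of $\bW$ and $\bW'$ are the cones of the unit and the counit for $K$.
The same finiteness argument, over $R$, shows that their cohomologies lie in $\cS(\Lambda)$ and $\cS(Y)$.
Thus Lemma \ref{lem specialization} applies.
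\end{proof}

\section{Modifying modules along du Val singularities} \label{sect du Val}

\subsection{Local structure}

We first show that a modifying module is constant along a trivial family of du Val singularities.

\begin{prop} \label{prop local}
Let $H \subset \SL_2(\CC)$ be a finite subgroup.
Put $N := \CC[[u, v, z_1, \dots, z_k]]$ and $B := N^H$.
Then every modifying $B$-module $M$ belongs to $\add N$.
\end{prop}

\begin{proof}
Let $I \subset \End_B(M)$ be the ideal of endomorphisms that factor through $\add N$, and put $Q := \End_B(M)/I$.
For a prime $\mathfrak{q}$, we have $Q_{\mathfrak{q}} = 0$ if and only if $M_{\mathfrak{q}} \in \add N_{\mathfrak{q}}$.
Suppose that $Q \neq 0$, and let $\mathfrak{q}$ be a minimal prime of its support.

Since $B$ is a direct summand of $N$, the module $M$ is a direct summand of the reflexive hull of $M \otimes_B N$.
This hull is a reflexive module over the regular ring $N$, so it is projective over $N$ in codimension two.
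Hence $\mathfrak{q}$ has height at least three.
By Lemma \ref{lem AG} (2), the ring $B_{\mathfrak{q}}$ is singular.
Thus $H$ is non-trivial, and $\mathfrak{q}$ strictly contains the prime $\mathfrak{p}$ of the singular locus, for which $B/\mathfrak{p} = \CC[[z_1, \dots, z_k]]$.

Put $\partial := \partial/\partial z_j$.
By a \textit{connection} on a module we mean an additive endomorphism $\nabla$ such that $\nabla(bm) = \partial(b)m + b\nabla(m)$.
The module $N$ has a connection $\nabla_N$, and connections pass to direct sums, direct summands and localizations.

On the punctured spectrum $U$ of $B_{\mathfrak{q}}$, the module $M$ is locally in $\add N$.
Its local connections therefore form a torsor under $\EEnd(M)|_U$.
Since $\End_B(M)_{\mathfrak{q}}$ has depth at least three, we have $H^1(U, \EEnd(M)) = 0$.
Hence $M_{\mathfrak{q}} = H^0(U, M)$ has a connection $\nabla$.

The commutator $[\nabla, -]$ is a connection on $\End_B(M)_{\mathfrak{q}}$.
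It preserves $I_{\mathfrak{q}}$.
Indeed, for linear maps $h : M_{\mathfrak{q}} \to N_{\mathfrak{q}}$ and $g : N_{\mathfrak{q}} \to M_{\mathfrak{q}}$ we have
\[ [\nabla, gh] = (\nabla g - g \nabla_N) h + g (\nabla_N h - h \nabla), \]
and the two maps in parentheses are linear.
Thus $Q_{\mathfrak{q}}$ has a connection, and its annihilator is stable under $\partial$.
In characteristic zero, the radical $\mathfrak{q}B_{\mathfrak{q}}$ of this annihilator is then also stable under $\partial$.

It follows that $\mathfrak{q}/\mathfrak{p}$ is a non-zero proper ideal of $\CC[[z_1, \dots, z_k]]$ that is stable under all partial derivatives.
This is impossible.
\end{proof}

\subsection{Set-up} \label{subsect setup}

We treat the three theorems together.
In each case we fix
\begin{enumerate}
\item[$\bullet$] an open subset $X^{\circ}$ of $X = \Spec R$ whose complement has codimension at least four,
\item[$\bullet$] a module-finite $R$-algebra $A$ with a deformation $\bA$, and
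\item[$\bullet$] a variety $T$ over $X^{\circ}$ with sheaves of algebras $\cA_m$ $(m \geq 0)$.
\end{enumerate}
They are defined as follows.

\begin{enumerate}
\item[(a)] Let $\pi : Y \to X$ be a projective symplectic resolution.
Take $X^{\circ}$ from Proposition \ref{prop strata}, and $\bR$ and $\bY$ from Theorem \ref{thm twistor}.
Put
\[ A := R, \quad \bA := \bR, \quad T := \pi^{-1}(X^{\circ}), \quad \cA_m := (\stsh_{\bY}/t^{m+1})|_T. \]
\item[(b)] Let $X = V/G$ with $G \subset \Symp(V)$ finite, and put $S := \CC[V]$.
Let $X^{\circ}$ be the image of the set of points whose stabilizer has a fixed subspace of codimension at most two.
Its complement has codimension at least four, since fixed subspaces are symplectic.
Let $\bS$ be $S[[t]]$ with the Moyal product.
Put
\[ A := S \rtimes G, \quad \bA := \bS \rtimes G, \quad T := X^{\circ}. \]
The Moyal product is given by $G$-invariant bidifferential operators.
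Hence $\bA/t^{m+1}$ localizes to a sheaf of algebras on $X$, and $\cA_m$ is its restriction to $T$.
Since $G$ contains no pseudo-reflections, we have $A \simeq \End_R(S)$ by Auslander's theorem \cite{Aus62}.
\item[(c)] Let $X$ be normal Gorenstein with $\codim_X \Sing(X) \geq 4$, and let $\bR$ be a commutative deformation of $R$ with $\bR_t$ regular.
Let $X^{\circ}$ be the smooth locus.
Put
\[ A := R, \quad \bA := \bR, \quad T := X^{\circ}, \quad \cA_m := \stsh_{\Spec \bR/t^{m+1}}|_T. \]
\end{enumerate}
In every case $\cA_0$ is a coherent $\stsh_T$-algebra, $\cA_m$ is flat over $\CC[t]/t^{m+1}$, and $\cA_m/t^m = \cA_{m-1}$.
There are compatible homomorphisms $\bA \to H^0(T, \cA_m)$.
We write $F$ for the fraction field of $R$.

\begin{prop} \label{prop bundle}
Let $M$ be a modifying $R$-module and $\Lambda := \End_R(M)$.
Then there is a coherent, locally projective right $\cA_0$-module $E$ with the following properties.
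\begin{enumerate}
\item[(1)] $H^0(T, \EEnd_{\cA_0}(E)) = \Lambda$, and $H^i(T, \EEnd_{\cA_0}(E)) = 0$ for $i = 1, 2$.
\item[(2)] $H^1(T, E)$ is a finitely generated torsion $R$-module.
\item[(3)] $H^0(T, E)$ is a finitely generated torsion free $R$-module.
The $(\Lambda \otimes F, A \otimes F)$-bimodule $H^0(T,E) \otimes_R F$ is simple, and its algebra of $A \otimes F$-linear endomorphisms is $\Lambda \otimes F$.
\end{enumerate}
\end{prop}

\begin{proof}
Proposition \ref{prop local} applies to the completion of $M$ at every closed point of $X^{\circ}$.
In particular, $M$ is maximal Cohen-Macaulay on $X^{\circ}$ and locally free on the smooth locus.

In case (c), put $E := M|_{X^{\circ}}$ and apply Lemma \ref{lem depth}.

In case (b), put $E := \Hom_R(S, M)|_{X^{\circ}}$.
The completion of $S$ at a closed point of $X^{\circ}$ is a direct sum of copies of the module $N$ of Proposition \ref{prop local}.
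Hence $M$ is locally in $\add S$ on $X^{\circ}$.
It follows that $E$ is locally projective over $\cA_0$, and that $\EEnd_{\cA_0}(E) = \Lambda|_{X^{\circ}}$.
In particular $E$ is maximal Cohen-Macaulay.
Lemma \ref{lem depth} gives (1) and (2), together with $H^0(T, E) = \Hom_R(S, M)$.
This equality implies (3).

In case (a), let $E$ be the quotient of $\pi^*M|_T$ by its torsion subsheaf.
This subsheaf consists of the sections supported on the exceptional locus, so the construction commutes with flat base change.

We recall the case of surfaces.
Let $\sigma$ be the minimal resolution of $\CC^2/H$, let $N_0$ be a reflexive module on $\CC^2/H$, and put $\mathcal{N} := \sigma^*N_0/\text{torsion}$.
By Artin and Verdier \cite{AV85}, $\mathcal{N}$ is a globally generated vector bundle with $\sigma_*\mathcal{N} = N_0$ and $R^1\sigma_*\mathcal{N}^{\vee} = 0$.
Since the fibers of $\sigma$ have dimension at most one, global generation gives $R^1\sigma_*\mathcal{N} = 0$ and $R^1\sigma_*\EEnd(\mathcal{N}) = 0$.
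By functoriality we also have $\End(\mathcal{N}) = \End(N_0)$.

Take $N_0 = \CC[u,v]$.
By Propositions \ref{prop strata} and \ref{prop local}, after completion at a closed point of $X^{\circ}$ the sheaf $E$ is a direct summand of a sum of copies of the pull-back of $\mathcal{N}$.
Hence $E$ is a vector bundle, and the natural maps
\[ M|_{X^{\circ}} \to R\pi_*E, \qquad \Lambda|_{X^{\circ}} \to R\pi_*\EEnd(E) \]
are isomorphisms.
The assertions again follow from Lemma \ref{lem depth}.
\end{proof}

\section{Deformation of non-commutative crepant resolutions} \label{sect deformation}

We keep the notations of Section \ref{subsect setup} and Proposition \ref{prop bundle}.
The following theorem lifts the algebra $\Lambda$.
It does not assert that the module $M$ lifts: in general we obtain only a lift of a submodule of $H^0(T,E)$.

\begin{thm} \label{thm lift}
There are a deformation $\bL$ of $\Lambda$ and a $(\bL, \bA)$-bimodule $\bM$ over $\CC[[t]]$ such that
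\begin{enumerate}
\item[(1)] $\bM$ is $t$-torsion free and $t$-adically separated,
\item[(2)] $\bM/t\bM$ is a non-zero sub-bimodule of $H^0(T, E)$, and
\item[(3)] $\bL \to \End_{\bA}(\bM)$ is an isomorphism.
\end{enumerate}
In particular, $\bM$ is finitely generated on each side.
\end{thm}

\begin{proof}
We divide the proof into three steps.

\vspace{2mm}
\noindent
\textbf{Step 1. Construction of $\bL$ and $\bM$}.

Put $E_0 := E$, and suppose that $E_0$ has been lifted to a locally projective $\cA_{m-1}$-module $E_{m-1}$.
Locally $E_{m-1}$ is the image of an idempotent matrix, so it lifts locally to $\cA_m$.
Two such lifts are locally isomorphic, and the sheaf of automorphisms of a lift is $\EEnd_{\cA_0}(E)$.
The obstruction to a global lift thus lies in $H^2(T, \EEnd_{\cA_0}(E)) = 0$.
We obtain a compatible system $(E_m)_{m \geq 0}$.
Put
\[ \bL := \varprojlim \End_{\cA_m}(E_m), \qquad \bM := \varprojlim H^0(T, E_m). \]

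By flatness there are exact sequences
\[ 0 \to E_j \xrightarrow{t^{m+1}} E_{j+m+1} \to E_m \to 0, \]
and similar ones for the sheaves of endomorphisms.
Take global sections and pass to the limit over $j$.
We see that $t$ is injective on $\bM$, and that the kernel of $\bM \to H^0(T, E_m)$ is $t^{m+1}\bM$.
This proves (1), and shows that $\bM/t\bM \subset H^0(T,E)$.

The same statements hold for $\bL$.
In addition, the transition maps that define $\bL$ are surjective, since $H^1(T, \EEnd_{\cA_0}(E)) = 0$.
Hence $\bL/t^{m+1}\bL = \End_{\cA_m}(E_m)$, and $\bL$ is a deformation of $\Lambda$.

\vspace{2mm}
\noindent
\textbf{Step 2. Non-vanishing of $\bM/t\bM$}.

For $m \geq 1$, let $\delta_m : H^0(T, E_{m-1}) \to H^1(T, E)$ be the connecting map of
\[ 0 \to E \xrightarrow{t^m} E_m \to E_{m-1} \to 0. \]
Multiplication by $t$ maps this sequence to the next one, and it is the identity on $E$.
Hence $\delta_{m+1}(ts) = \delta_m(s)$.
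The images of the $\delta_m$ therefore form an increasing chain of $A$-submodules of $H^1(T, E)$.
By Proposition \ref{prop bundle} (2), there is an integer $c \geq 1$ such that this chain is constant for $m \geq c$.

Let $m > c$ and $s \in H^0(T, E_{m-1})$.
There is a section $s' \in H^0(T, E_{c-1})$ with
\[ \delta_m(s) = \delta_c(s') = \delta_m(t^{m-c}s'), \]
and then $s - t^{m-c}s'$ lifts to $E_m$.
Starting from any $s_c \in H^0(T, E_c)$, we obtain in this way sections $s_m \in H^0(T, E_m)$ with $s_m \equiv s_{m-1}$ modulo $t^{m-c}$.
Their images in each $H^0(T, E_j)$ are eventually constant.
They define an element of $\bM$ that has the same image in $H^0(T, E)$ as $s_c$.

Thus $\bM/t\bM$ is the image of $H^0(T, E_c) \to H^0(T, E)$.
The cokernel of this map embeds into $H^1(T, E_{c-1})$, which has a finite filtration whose factors are subquotients of $H^1(T, E)$.
So the cokernel is a torsion $R$-module.
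Since $H^0(T,E)$ is non-zero and torsion free, we obtain (2).

\vspace{2mm}
\noindent
\textbf{Step 3. The endomorphism algebra of $\bM$}.

Put $K := \bM/t\bM$.
By (2) and Proposition \ref{prop bundle} (3), we have $K \otimes F = H^0(T, E) \otimes F$.
Hence $\End_A(K)$ is a subalgebra of $\Lambda \otimes F$ that contains $\Lambda$ and is finite over $R$.
By Lemma \ref{lem AG} (1), it is equal to $\Lambda$.
Consider the homomorphisms
\[ \Lambda = \bL/t\bL \to \End_{\bA}(\bM)/t \End_{\bA}(\bM) \to \End_A(K) = \Lambda. \]
Their composite is the identity, and the second one is injective because $\bM$ is $t$-torsion free.
Thus $\bL \to \End_{\bA}(\bM)$ is an isomorphism modulo $t$.
Its source is complete, and its target is separated and $t$-torsion free.
Hence it is an isomorphism.
\end{proof}

\section{Proofs of the main theorems} \label{sect proofs}

\subsection{Commutative deformations}

\begin{lem} \label{lem generic}
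In cases (a) and (c), there is a non-zero reflexive $\bR$-module $\bP$ such that $\bL \simeq \End_{\bR}(\bP)$ and $\bP_t$ is projective over $\bR_t$.
\end{lem}

\begin{proof}
Since $R$ is a Cohen-Macaulay domain, so is $\bR$.
It is regular at the prime $(t)$ and away from $t = 0$, so it is normal by Serre's criterion.
The $\bR$-module $\bM$ is torsion free, because it is separated and $t$-torsion free and $\bM/t\bM$ is torsion free over $R$.
The algebra $\bL = \End_{\bR}(\bM)$ is maximal Cohen-Macaulay over $\bR$, because $\bL/t\bL = \Lambda$ is so over $R$ and $t$ lies in the Jacobson radical.

Let $\bP$ be the reflexive hull of $\bM$.
The map $\End_{\bR}(\bM) \to \End_{\bR}(\bP)$ between reflexive modules is an isomorphism in codimension one, and hence is an isomorphism.
Thus $\bP$ is modifying.
Since $\bR_t$ is regular, $\bP_t$ is projective by Lemma \ref{lem AG} (2).
\end{proof}

\begin{thm} \label{thm resolution}
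Let $\pi : Y \to X$ be a projective symplectic resolution of an affine symplectic variety, and $\Lambda$ an NCCR of $X$.
Then there is a coherent sheaf $K$ on $Y$, with an $R$-linear action of $\Lambda$, such that
\[ - \Lot_{\Lambda} K : \D(\Lambda) \to \D(Y) \]
is a motivic equivalence.
\end{thm}

\begin{proof}
Take $\bL$ and $\bP$ from Theorem \ref{thm lift} and Lemma \ref{lem generic} in case (a).
Let $\bK$ be the quotient of $\varpi^*\bP$ by its $t$-power torsion.
The algebra $\bL$ acts on $\bK$.
Since $\varpi$ is an isomorphism over $t \neq 0$, we have $\bK_t = \bP_t$.
This is a non-zero vector bundle with endomorphism algebra $\bL_t$.
Hence Proposition \ref{prop variety} applies.
\end{proof}

\begin{thm} \label{thm smoothable}
Let $X$ be a smoothable normal Gorenstein affine variety with $\codim_X \Sing(X) \geq 4$, and let $\Lambda$ and $\Lambda'$ be NCCRs of $X$.
Then there is a motivic equivalence $\D(\Lambda) \to \D(\Lambda')$.
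\end{thm}

\begin{proof}
Lemma \ref{lem generic} in case (c) gives deformations $\bL = \End_{\bR}(\bP)$ and $\bL' = \End_{\bR}(\bP')$.
The bimodule $\bK := \Hom_{\bR}(\bP', \bP)$ is finite and torsion free over $\bR$.
Since $\bP_t$ and $\bP'_t$ are non-zero projective modules over a domain, $\bK_t$ gives a Morita equivalence.
Hence Proposition \ref{prop algebra} applies.
\end{proof}

\subsection{Quantization}

In case (b), the regularity of $\bR_t$ is replaced by the following well-known property.

\begin{lem} \label{lem simple}
The ring $\bA_t = \bS_t \rtimes G$ is simple.
\end{lem}

\begin{proof}
Let $J \subset \bS_t$ be a non-zero two-sided ideal.
The ideal $J \cap \bS$ is $t$-saturated and stable under $t^{-1}[a, -]$ for all $a \in \bS$.
Its image in $S$ is thus a non-zero Poisson ideal, so it is all of $S$.
Hence $J$ contains a unit, and $\bS_t$ is simple.

Suppose that $g \in G$ acts on $\bS_t$ as conjugation by a unit $w$.
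After multiplying $w$ by a power of $t$, we may assume that $w \in \bS \setminus t\bS$.
Reducing the identity $wa = g(a)w$ modulo $t$, we find that $g = 1$.
The skew group ring of a group of outer automorphisms of a simple ring is simple \cite[Proposition 7.8.12]{MR01}.
\end{proof}

\begin{thm} \label{thm quotient}
Let $G \subset \Symp(V)$ be a finite subgroup and $\Lambda$ an NCCR of $V/G$.
Then there is a motivic equivalence $\D(\Lambda) \to \D(\CC[V] \rtimes G)$.
\end{thm}

\begin{proof}
Take $\bL$ and $\bM$ from Theorem \ref{thm lift} in case (b), and put $K := \bM/t\bM$.
It suffices to prove that $\bM_t$ is projective over $\bA_t$.
Indeed, $\bM_t$ is then a generator by Lemma \ref{lem simple}, and its endomorphism algebra is $\bL_t$.
So Proposition \ref{prop algebra} applies to $\bK := \bM$.

For a finitely generated left $\bA$-module $Q$, put
\[ \rho(Q) := \rk_R (Q/tQ) - \rk_R \Ker(t : Q \to Q). \]
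By the snake lemma, $\rho$ is additive in exact sequences.
It vanishes on modules killed by $t$, and hence on modules killed by a power of $t$.
It is non-negative on $t$-torsion free modules, and therefore on all finitely generated modules.

Fix $i > 0$ and consider the $(\bA, \bL)$-bimodule $Q^i := \Ext^i_{\bA}(\bM, \bA)$.
It is finitely generated over $\bA$, and hence $t$-adically separated.
There is an embedding of bimodules
\[ Q^i/tQ^i \hookrightarrow \Ext^i_{\bA}(\bM, A) = \Ext^i_A(K, A). \]
The right hand side is $R$-central and finite over $R$.
It is a torsion $R$-module, because $A \otimes F$ is a matrix algebra.
Hence $Q^i$ is also finitely generated over $\bL$, and its quotient $Q$ by the $t$-power torsion satisfies $\rho(Q) = 0$.

Let $q_1, \dots, q_k$ generate $Q$ over $\bL$.
The kernel of
\[ \bA \to Q^{\oplus k}, \qquad a \mapsto (aq_1, \dots, aq_k) \]
is the annihilator of $Q$, which is a $t$-saturated two-sided ideal.
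If $Q \neq 0$, this ideal is zero by Lemma \ref{lem simple}.
We would then have $0 < \rho(\bA) \leq k\rho(Q) = 0$, which is absurd.

Thus $\Ext^i_{\bA_t}(\bM_t, \bA_t) = 0$ for all $i > 0$.
Since $\bM_t$ is finitely generated and has finite projective dimension, it is projective.
\end{proof}

\section{Examples} \label{sect example}

\subsection{Invariants and Euler forms}

Let $x \in X$ be a closed point.
The group $K_0(\D_x(\Lambda))$ is free on the classes of the simple $\Lambda$-modules at $x$.
It carries the Euler form $\chi(a, b) := \sum_i (-1)^i \dim \Hom(a, b[i])$.

\begin{cor} \label{cor invariants}
In the situation of Theorem \ref{thm resolution}, we have
\begin{gather*}
K_i(\Lambda) \simeq K_i(Y), \qquad \HH_i(\Lambda) \simeq \bigoplus_{p-q=i} H^q(Y, \Omega_Y^p), \\
\HP_i(\Lambda) \simeq \bigoplus_{j \equiv i \bmod 2} H^j(Y, \CC).
\end{gather*}
In particular, $\dim \HP_0(\Lambda) - \dim \HP_1(\Lambda)$ is the stringy Euler number of $X$.
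Moreover, each functor in Theorems \ref{thm resolution}, \ref{thm smoothable} and \ref{thm quotient} induces an isometry on $K_0(\D_x(-))$.
\end{cor}

\begin{proof}
The three invariants are additive.
For the Hochschild and periodic cyclic homology of $Y$, see \cite{Kel98, Wei97}.
The stringy Euler number of $X$ is the Euler number of the crepant resolution $Y$.
Finally, a motivic equivalence $\Phi$ is bijective on $K_0(\D_x(-))$, and
\[ \chi(\Phi a, \Phi b) = \chi(a, \Psi \Phi b) = \chi(a, b). \qedhere \]
\end{proof}

\begin{eg} \rm
Let $B$ be a partial flag variety with Euler number $e$.
Put $Y := T^*B$ and $X := \Spec H^0(Y, \stsh_Y)$, and let $x \in X$ be the vertex.
This covers the nilpotent cones and the closures of the nilpotent orbits of type A.

The fiber over $x$ is the zero section $\iota : B \hookrightarrow Y$, so $K_0(\D_x(Y)) = K_0(B) \simeq \mathbb{Z}^e$.
The Koszul resolution gives
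\[ \chi(\iota_*a, \iota_*b) = \sum_p (-1)^p \chi(B, a^{\vee} \otimes b \otimes \Omega^p_B) = e \cdot \rk(a) \rk(b). \]
Hence every NCCR of $X$ has exactly $e$ simple modules $S_1, \dots, S_e$ at $x$, and
\[ \chi(S_i, S_j) = e \, a_i a_j \]
for some integers $a_1, \dots, a_e$ with greatest common divisor one.
In particular, if $e \geq 3$, no NCCR of $X$ has a spherical simple module at $x$.
\end{eg}

\begin{eg} \rm
Let $G \subset \Symp(V)$ be finite and let $x \in V/G$ be the origin.
For every NCCR $\Lambda$ of $V/G$, the lattice $K_0(\D_x(\Lambda))$ is isometric to the lattice of virtual characters of $G$ with the form
\[ (\alpha, \beta) \mapsto \frac{1}{|G|} \sum_{g \in G} \overline{\alpha(g)} \, \beta(g) \det(1 - g). \]
The eigenvalues of $g$ come in pairs $(\lambda, \bar{\lambda})$, so $\det(1-g) \geq 0$.
The Euler form is therefore positive semi-definite.
Its rank is the number of conjugacy classes of elements $g$ with $V^g = 0$.
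\end{eg}

\subsection{A counter-example}

Theorem \ref{thm lift} fails in case (c) if we allow singularities in codimension three.
Let $R := \CC[x,y,z,w]/(xy - zw)$.
Let $\bR$ be the $t$-adic completion of $\CC[x,y,z,w]$, where $t := xy - zw$.
This is a regular ring and a deformation of $R$.

Suppose that the NCCR $\Lambda := \End_R(R \oplus (x,z))$ lifts as in Theorem \ref{thm lift}.
The proof of Lemma \ref{lem generic} then gives $\bL = \End_{\bR}(\bP)$ with $\bP$ modifying, and $\bP$ is projective by Lemma \ref{lem AG} (2).
So $\Lambda$ would be projective over $R$, which it is not.

\begin{thebibliography}{VdB22}

\bibitem[AG60]{AG60} M. Auslander and O. Goldman, \textit{Maximal orders}, Trans. Amer. Math. Soc. \textbf{97} (1960).

\bibitem[Aus62]{Aus62} M. Auslander, \textit{On the purity of the branch locus}, Amer. J. Math. \textbf{84} (1962).

\bibitem[AV85]{AV85} M. Artin and J.-L. Verdier, \textit{Reflexive modules over rational double points}, Math. Ann. \textbf{270} (1985).

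\bibitem[Bea00]{Bea00} A. Beauville, \textit{Symplectic singularities}, Invent. Math. \textbf{139} (2000).

\bibitem[BK04]{BK04} R. Bezrukavnikov and D. Kaledin, \textit{McKay equivalence for symplectic resolutions of quotient singularities}, Proc. Steklov Inst. Math. \textbf{246} (2004).

\bibitem[DD22]{DD22} T. De Deyn, \textit{A note on affine cones over Grassmannians and their stringy $E$-functions}, arXiv:2203.06040.

\bibitem[Eno26]{Eno26} I. Enomoto, \textit{Non-commutative crepant resolutions and stability conditions via reduction modulo regular sequences}, arXiv:2611.41485.

\bibitem[Har17]{Har17} W. Hara, \textit{Deformation of tilting-type derived equivalences for crepant resolutions}, arXiv preprint (2017).

\bibitem[HS26]{HS26} X. Hu and M. Schimpf, \textit{Minimal categorical resolutions need not exist}, arXiv:2612.34707.

\bibitem[Huy97]{Huy97} D. Huybrechts, \textit{Birational symplectic manifolds and their deformations}, J. Differential Geom. \textbf{45} (1997).

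\bibitem[IR08]{IR08} O. Iyama and I. Reiten, \textit{Fomin-Zelevinsky mutation and tilting modules over Calabi-Yau algebras}, Amer. J. Math. \textbf{130} (2008).

\bibitem[IW13]{IW13} O. Iyama and M. Wemyss, \textit{On the noncommutative Bondal-Orlov conjecture}, J. Reine Angew. Math. \textbf{683} (2013).

\bibitem[Kal06]{Kal06} D. Kaledin, \textit{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).

\bibitem[Kal08]{Kal08} D. Kaledin, \textit{Derived equivalences by quantization}, Geom. Funct. Anal. \textbf{17} (2008), arXiv:math/0504584.

\bibitem[Kar18]{Kar18} J. Karmazyn, \textit{Deformations of algebras defined by tilting bundles}, J. Algebra \textbf{513} (2018), arXiv:1505.04049.

\bibitem[Kel98]{Kel98} B. Keller, \textit{On the cyclic homology of ringed spaces and schemes}, Doc. Math. \textbf{3} (1998).

\bibitem[Los21]{Los21} I. Losev, \textit{Derived equivalences for symplectic reflection algebras}, Int. Math. Res. Not. (2021).

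\bibitem[MR01]{MR01} J. C. McConnell and J. C. Robson, \textit{Noncommutative Noetherian rings}, Graduate Studies in Mathematics \textbf{30}, Amer. Math. Soc., 2001.

\bibitem[Nam04]{Nam04} Y. Namikawa, \textit{Mukai flops and derived categories II}, in: Algebraic structures and moduli spaces, CRM Proc. Lecture Notes \textbf{38}, 2004.

\bibitem[Nam11]{Nam11} Y. Namikawa, \textit{Poisson deformations of affine symplectic varieties}, Duke Math. J. \textbf{156} (2011).

\bibitem[Rie14]{Rie14} U. Rie{\ss}, \textit{On the Chow ring of birational irreducible symplectic varieties}, Manuscripta Math. \textbf{145} (2014).

\bibitem[SGA2]{SGA2} A. Grothendieck, \textit{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Tab05]{Tab05} G. Tabuada, \textit{Invariants additifs de dg-cat\'egories}, Int. Math. Res. Not. (2005).

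\bibitem[VdB04]{VdB04} M. Van den Bergh, \textit{Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[VdB22]{VdB22} M. Van den Bergh, \textit{Non-commutative crepant resolutions, an overview}, arXiv:2207.09703.

\bibitem[Wei97]{Wei97} C. Weibel, \textit{The Hodge filtration and cyclic homology}, $K$-Theory \textbf{12} (1997).

\end{thebibliography}

\end{document}
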